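\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture (Levin)}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Geometry, almost integral points and defects of entire curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

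\noindent{\bf Abstract:} Take ample divisors on a projective variety of dimension $d$, with at most $\delta$ of them through any point. We prove that the defects of a rational point of large height (resp.\ of an entire curve) along these divisors add up to at most $(1+o(1))\,\delta d/\ln d$ as $d\to\infty$. We also prove that this order of growth is attained as soon as $\delta\ge2d$. For divisors in general position, the best constant has order $d^2/\ln d$, whereas it is $2d$ for hyperplanes.

\section{Introduction}

Fix a number field $K$ and a finite set $S$ of places of $K$ containing the archimedean ones. Let $X$ be a projective variety over $K$ of dimension $d\ge1$, and let $D$ be an effective divisor on $X$. The height ${\rm h}_D(P)$ of a point $P\in(X-D)(K)$ is a sum of non-negative local terms. Write ${\rm m}_S(D;P)$ for the part that comes from $S$, and call
$$\df_S(D;P)=\frac{{\rm m}_S(D;P)}{{\rm h}_D(P)}\in[0,1]$$
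the {\it defect} of $P$ along $D$. On an $S$-integral subset of $X-D$, the defect tends to $1$ as the height grows.

Our problem is to bound the total defect $\sum_i\df_S(D_i;P)$ for a family $D_1,\dots,D_r$ of positive divisors, in terms of the largest number $\delta$ of them that share a point. It is the quantitative form of the problem addressed by the following conjecture \cite{Lev}.

\begin{conjecture}
Let $D_1,\dots,D_r$ be ample effective divisors on $X$, at most $\delta$ of which pass through any point. If $r>2\delta$, then every $S$-integral subset of $X-\bigcup_iD_i$ is finite, and $X-\bigcup_iD_i$ contains no entire curve.
\end{conjecture}

For hyperplanes, the number $2\delta$ is in fact a bound for the total defect, by the theorems of Nochka \cite{Noc} and Ru--Wong \cite{RWo}. Eremenko and Sodin \cite{ES} proved the same bound for entire curves and hypersurface sections. Recent work on Nochka's constant for general varieties includes \cite{HL2,NC}.

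When nothing relates the classes of the $D_i$, the method of Corvaja and Zannier \cite{CZ} has instead produced bounds proportional to $d\delta$. Levin \cite{Lev} proved his conjecture for $r>2d\delta$. Autissier \cite{Aut1} proved quasi-hyperbolicity for $d\delta$ almost ample divisors that meet properly in pairs ($d,\delta\ge2$). Quantitative results in this setting are given in \cite{HR}. For properly intersecting divisors, $2d$ of them suffice for quasi-hyperbolicity \cite{Aut2}; see also \cite{RV}. But proper intersection is lost on subvarieties, and the bound for finiteness recorded in \cite{HL1} is $2d^2$.

One may thus ask whether the extra factor $d$ comes from the method. We show that for the total defect it can be divided by $\ln d$, and by no more. Definitions are in Section 2.

\begin{theorem}\label{A}
There are constants $\kappa_d\le2d$, with $\kappa_d\sim d/\ln d$ as $d\to\infty$, for which the following holds. Let $X$ be a projective variety over $K$ of dimension $d$. Let $D_1,\dots,D_r$ be nef and big effective divisors on $X$, at most $\delta$ of which pass through any point, and put $Y=X-\bigcup_iD_i$. For every $\eps>0$, the set of $P\in Y(K)$ such that
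$$\sum_{i=1}^r\df_S(D_i;P)\ge\kappa_d\,\delta+\eps$$
is not Zariski dense. It is finite if the $D_i$ are ample.
\end{theorem}

The divisors may have common components. In particular, $S$-integral sets are not dense once $r>\kappa_d\delta$, and $(1+o(1))\,d^2/\ln d$ ample divisors in general position force finiteness.

The order of growth in Theorem \ref{A} is optimal, even under the hypotheses of \cite{Aut1}:

\begin{theorem}\label{B}
Let $d$ be large enough and let $\delta>d$. There is a product $X$ of projective spaces over $\QQ$, of dimension $d$, with very ample effective divisors $D_1,\dots,D_r$ such that:
\begin{itemize}
\item the $D_i$ meet properly in pairs, and at most $\delta$ of them pass through any point;
\item for some $S$, a Zariski dense set of rational points $P$ satisfies
$$\sum_{i=1}^r\df_S(D_i;P)\ge\frac{d}{3\ln d}\,(\delta-d).$$
\end{itemize}
\end{theorem}

For divisors in general position, Theorem \ref{A} bounds the total defect by $(1+o(1))\,d^2/\ln d$. This order is also optimal. Moreover, no linear bound holds even for points that are nearly integral along every divisor:

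\begin{theorem}\label{C}
Let $0<\eps<1$ and let $d$ be large enough. Each of the following statements holds for some product of projective spaces over $\QQ$ of dimension $d$, some very ample effective divisors $D_1,\dots,D_r$ that meet properly, some $S$, and infinitely many rational points $P$ outside the $D_i$:
\begin{itemize}
\item[(a)] $\displaystyle\sum_{i=1}^r\df_S(D_i;P)\ge\frac{d^2}{11\ln d}$;
\item[(b)] $r\ge\frac13\sqrt\eps\,d^{3/2}$, and $\df_S(D_i;P)\ge1-\eps$ for every $i$.
\end{itemize}
\end{theorem}

Thus the quantitative form of Levin's conjecture is false, whatever constant replaces $2$. The conjecture itself concerns defects equal to $1$, and we neither prove nor refute it. A proof of Vojta's conjecture has recently been announced (see the account in \cite[\S1.4]{GHX}); nothing here depends on it.

The arithmetic input for Theorem \ref{A} is the Subspace Theorem, used through expected orders of vanishing as in \cite{CZ,Aut1,MR,RWa,RV}. The new point is the polarization, which we choose at random. The loci where many $D_i$ meet overlap little, and Markov's inequality for polynomials then shows that most of them impose very few conditions on sections. This gains the factor $\ln d$.

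The examples start from a number $z$ that is close to $N$ different integers at $N$ different primes, each time with defect about $1/N$. A chain of about $\ln N$ cubings amplifies each of these weak approximations into a defect close to $1/3$.

Vojta's dictionary \cite{Voj} suggests analogues for entire curves, and they hold. Here $\df(D;f)$ is the Nevanlinna defect.

\begin{theorem}\label{D}
Let $X$ be a complex projective variety of dimension $d$. Let $D_1,\dots,D_r$ be nef and big effective divisors on $X$, at most $\delta$ of which pass through any point. Every Zariski dense entire curve $f$ on $X$ satisfies
$$\sum_{i=1}^r\df(D_i;f)\le\kappa_d\,\delta.$$
If the $D_i$ are ample, this holds for every entire curve not contained in $\bigcup_iD_i$.
\end{theorem}

\begin{theorem}\label{E}
In each of the examples of Theorems \ref{B} and \ref{C}, there is an entire curve $f$ of finite order, not contained in $\bigcup_iD_i$, whose defects $\df(D_i;f)$ satisfy the same lower bounds. In the case of Theorem \ref{B}, it is Zariski dense.
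\end{theorem}

In particular, the defect relation of Eremenko and Sodin does not extend to ample divisors with arbitrary classes.

\section{Definitions and statements}

\subsection{Geometry}

The base field has characteristic zero. Varieties are geometrically integral, and divisors are Cartier. For an effective divisor $D$, we write $1_D$ for the canonical section of $\mathcal O_X(D)$. On a smooth variety, effective divisors {\bf meet properly} if any $q$ of them intersect in codimension at least $q$. They {\bf meet properly in pairs} if no two have a common component.

Let $X$ be a normal projective variety of dimension $n\ge1$. The volume of a divisor $L$ is $\vol(L)=\lim_m n!\,h^0(X,mL)/m^n$. It extends to a continuous function of the numerical class of an $\RR$-divisor, homogeneous of degree $n$. It does not decrease when an effective divisor is added, and it equals $\langle L^n\rangle$ when $L$ is nef. See \cite[\S2.2 and Example 11.4.7]{Laz}.

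\begin{definition}
For a big $\RR$-divisor $L$ and a non-zero effective divisor $F$, put
$$\beta(L;F)=\frac1{\vol(L)}\int_0^\infty\vol(L-xF)\,{\rm d}x.$$
This is continuous and homogeneous of degree $1$ in $L$.
\end{definition}

\begin{definition}
A family $D_1,\dots,D_r$ of effective divisors on $X$ is {\bf principal} if, for every $J\subset\{1,\dots,r\}$ and every integer $b$ with $1\le b\le\#J$, the ideal sheaf
$$\sum_{B\subset J,\ \#B=b}\mathcal O_X\Bigl(-\sum_{i\in B}D_i\Bigr)$$
is invertible. We then write it as $\mathcal O_X(-E_{J,b})$, and we put $F_J=E_{J,1}$.
\end{definition}

Every family becomes principal on the normalized blow-up of the product of these ideals. The support of $F_J$ is $\bigcap_{i\in J}D_i$.

Let $D_1,\dots,D_r$ be a principal family of nef and big effective divisors. Let $\mathcal P_s$ be the set of subsets $I\subset\{1,\dots,r\}$ with $\#I=s$ and $F_I\ne0$.

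\begin{definition}
A family $(\tau_I)_{I\in\mathcal P_s}$ of non-negative reals is {\bf admissible} if
\begin{equation}\label{a}
\sum_{I\ni i}\tau_I\le1\qquad\text{for all }i,
\end{equation}
\begin{equation}\label{b}
\sum_{I}\tau_I\,\beta\Bigl(\sum_ia_iD_i;F_I\Bigr)\le\sum_ia_i\qquad\text{for all }a\in\RR_+^r-\{0\}.
\end{equation}
Let $Q_s$ be the supremum of $\sum_I\tau_I$ over admissible families (so $Q_s=0$ if $\mathcal P_s$ is empty). We put
$$\mu(D_1,\dots,D_r)=\sum_{s=1}^rQ_s.$$
\end{definition}

The following estimate is proved in Section 4.

\begin{theorem}\label{geo}
There are constants $\kappa_d\le2d$, with $\kappa_d\sim d/\ln d$, for which the following holds. Let $X$ be a normal projective variety with $1\le\dim X\le d$. Let $D_1,\dots,D_r$ be a principal family of nef and big effective divisors on $X$, at most $\delta$ of which pass through any point. Then $\mu(D_1,\dots,D_r)\le\kappa_d\,\delta$.
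\end{theorem}

\begin{definition}
Let $D_1,\dots,D_r$ be nef and big effective divisors on any projective variety $X$. We let $\mu^*(D_1,\dots,D_r)$ be the supremum of $\mu(n_1\pi^*D_1,\dots,n_r\pi^*D_r)$. It is taken over all positive integers $n_i$ and all birational morphisms $\pi:X'\to X$, with $X'$ normal and projective, for which this family is principal.
\end{definition}

\subsection{Defects}

Over a number field $K$, we normalize absolute values so that the product formula holds. For an effective divisor $D$, we choose an adelic metric on $\mathcal O_X(D)$ with $\|1_D\|_v\le1$ for all $v$, the inequality being strict at archimedean places. We put $\lambda_{D,v}=-\ln\|1_D\|_v$ and, for $P\in(X-D)(K)$,
$${\rm h}_D(P)=\sum_v\lambda_{D,v}(P)>0,\qquad{\rm m}_S(D;P)=\sum_{v\in S}\lambda_{D,v}(P).$$
Another choice of metric changes both by $O(1)$.

Over $\CC$, an {\bf entire curve} on $X$ is a non-constant holomorphic map $f:\CC\to X(\CC)$. We choose a metric with $\|1_D\|\le1$ and put $\lambda_D=-\ln\|1_D\|$. If $f(\CC)\not\subset D$, let
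$${\rm m}_{D;f}(t)=\int_0^{2\pi}\lambda_D(f(te^{i\varphi}))\,\frac{{\rm d}\varphi}{2\pi},$$
and let ${\rm T}_{D;f}$ be the characteristic function of $f$ with respect to $\mathcal O_X(D)$. The first main theorem gives ${\rm m}_{D;f}\le{\rm T}_{D;f}+O(1)$. When ${\rm T}_{D;f}$ tends to infinity, we put
$$\df(D;f)=\liminf_{t\to\infty}\frac{{\rm m}_{D;f}(t)}{{\rm T}_{D;f}(t)}.$$

Theorems \ref{critA} and \ref{critB} below state that $\mu^*$ bounds the total defect of generic rational points and of Zariski dense entire curves. Multiples and pull-backs do not increase $\delta$, so Theorem \ref{geo} gives $\mu^*\le\kappa_d\delta$. This yields the first assertions of Theorems \ref{A} and \ref{D}.

Suppose now that the $D_i$ are ample. If the set in Theorem \ref{A} were infinite, its closure would have an irreducible component $X_1$ of positive dimension. This component has dense $K$-points, so it is geometrically integral, and it lies in no $D_i$. Theorems \ref{geo} and \ref{critA}, applied to the ample divisors $D_{i|X_1}$, give a contradiction. For Theorem \ref{D}, we restrict in the same way to the Zariski closure of $f(\CC)$.

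All the lower bounds come from the next statement, proved in Section 5.

\begin{theorem}\label{ex}
Let $N\ge2$, $g,k,M\ge1$ and $n\ge Nk+1$ be integers. Put $\gamma=1+g+\dots+g^k$ and let $0<\theta<\gamma/(g\gamma+N)$. Consider, over $\QQ$,
$$Z=\PP^1\times(\PP^k)^N\times\PP^{n-Nk-1},\qquad X=Z\times\PP^M,$$
and identify $Z$ with $Z\times\{(1:0:\dots:0)\}$. There are $r=NM$ very ample effective divisors $D_1,\dots,D_r$ on $X$ with the following properties.
\begin{itemize}
\item[(i)] They meet properly, none contains $Z$, and their restrictions to $Z$ meet properly in pairs.
\item[(ii)] For some $S$, the points $P\in(Z-\bigcup_iD_i)(\QQ)$ with $\df_S(D_i;P)\ge\theta$ for all $i$ are Zariski dense in $Z$.
\item[(iii)] Some entire curve $f$ of finite order, Zariski dense in $Z$, has $\df(D_i;f)\ge\theta$ for all $i$.
\end{itemize}
\end{theorem}

Let us deduce Theorems \ref{B}, \ref{C} and \ref{E}. For large $n$, take
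$$g=3,\qquad k=\lceil\ln n/\ln3\rceil,\qquad N=\lfloor(n-1)/k\rfloor.$$
Then $\gamma\ge n$, so $N/\gamma\to0$ and we may let $\theta\to1/3$. The total defect is at least
$$NM\theta=\Bigl(\frac{\ln3}3+o(1)\Bigr)\frac{nM}{\ln n},$$
uniformly in $M$. At most $n+M$ of the divisors pass through a point. Theorem \ref{B} follows by working on $Z$ with $n=d$ and $M=\delta-d$. Theorem \ref{C}(a) follows by working on $X$ with $n=\lfloor d/2\rfloor$ and $M=d-n$, since $(\ln3)/12>1/11$.

For Theorem \ref{C}(b), take $g=1$, $n=\lfloor d/3\rfloor$, $M=d-n$, $k=\lceil\sqrt{n/\eps}\,\rceil$ and $N=\lfloor(n-1)/k\rfloor$. Then $N\le\eps k$, so $\theta=1-\eps$ is allowed, and $r\sim\frac2{3\sqrt3}\sqrt\eps\,d^{3/2}$. In all three cases, (iii) gives Theorem \ref{E}.

\begin{remark}
The values $g=2$, $k=3$, $N=10$, $n=31$, $M=36$ give a total defect close to $135$ in dimension $d=67$, so the bound $2d$ already fails there. The values $g=1$, $N=3$, $n=3k+1$, $M=2n+1$ give exactly $2d+1$ divisors in dimension $d=9k+4$, each with defect at least $1-27/d$.
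\end{remark}

\section{Proof of the criteria}

\subsection{Reminders}

We use the theorems of Schmidt--Schlickewei and of Cartan in the following form \cite[\S2]{RV}.

\begin{proposition}\label{sub}
Let $L$ be a big divisor on a projective variety $X$, with $q=h^0(X,L)\ge1$, and give $\mathcal O_X(L)$ a metric. Let $\mathcal B_1,\dots,\mathcal B_N$ be bases of $\Gamma(X,L)$, and let $\eps>0$.
\begin{itemize}
\item[(a)] Over a number field $K$, all $P\in X(K)$ outside some proper closed subset satisfy
$$\sum_{v\in S}\max_j\sum_{\sigma\in\mathcal B_j}\ln\|\sigma(P)\|_v^{-1}\le(q+\eps)\,{\rm h}_L(P).$$
\item[(b)] Over $\CC$, let $f$ be a Zariski dense entire curve. All $t$ outside a set of finite Lebesgue measure satisfy
$$\int_0^{2\pi}\max_j\sum_{\sigma\in\mathcal B_j}\ln\|\sigma(f(te^{i\varphi}))\|^{-1}\frac{{\rm d}\varphi}{2\pi}\le(q+\eps)\,{\rm T}_{L;f}(t).$$
\end{itemize}
\end{proposition}

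The next lemma is the usual way of bringing $\beta$ into these inequalities.

\begin{lemma}\label{bases}
Let $L$ be a big divisor on a normal projective variety $X$. Let $F_1,\dots,F_N$ be non-zero effective divisors, and let $0<\eps<1$. There are an integer $m\ge1$, with $q=h^0(X,mL)\ge1$, and bases $\mathcal B_1,\dots,\mathcal B_N$ of $\Gamma(X,mL)$ such that
$$\sum_{\sigma\in\mathcal B_j}\dv(\sigma)\ge(1-\eps)\,mq\,\beta(L;F_j)\,F_j\qquad\text{for all }j.$$
\end{lemma}

\begin{proof}
Choose $\mathcal B_j$ adapted to the filtration by the spaces $\Gamma(X,mL-kF_j)$. The left side is then at least $\bigl(\sum_{k\ge1}h^0(X,mL-kF_j)\bigr)F_j$. Fix an integer $R\ge1$ and let $m\to\infty$ through multiples of $R$. Grouping the values of $k$ into blocks of length $m/R$ gives
$$\liminf_m\frac1{mq}\sum_{k\ge1}h^0(X,mL-kF_j)\ge\frac1{R\vol(L)}\sum_{i\ge1}\vol\Bigl(L-\frac iRF_j\Bigr).$$
The right side tends to $\beta(L;F_j)>0$ as $R\to\infty$.
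\end{proof}

\subsection{Arithmetic case}

\begin{theorem}\label{critA}
Let $D_1,\dots,D_r$ be nef and big effective divisors on a projective variety $X$ over $K$, and let $c>\mu^*=\mu^*(D_1,\dots,D_r)$. The points $P\in(X-\bigcup_iD_i)(K)$ with $\sum_i\df_S(D_i;P)\ge c$ are not Zariski dense.
\end{theorem}

\begin{proof}
Suppose they are dense. Since $X$ has only countably many closed subsets, we can choose a sequence $(P_\nu)$ of such points that eventually leaves each proper closed subset. Fix $0<\eps<1$ with $\mu^*<(1-\eps)c$.

\medskip
{\it Step 1: we equalize the heights.} Let $A$ be ample. By Northcott's theorem, ${\rm h}_A(P_\nu)\to\infty$. As $D_i$ is big, Kodaira's lemma shows that ${\rm h}_{D_i}(P_\nu)/{\rm h}_A(P_\nu)$ eventually lies between two positive constants. After extraction, it tends to some $\theta_i>0$. Take $\Theta$ large, and put $n_i=\lfloor\Theta/\theta_i\rfloor$ and $H_\nu=\Theta\,{\rm h}_A(P_\nu)$. Replacing $D_i$ by $n_iD_i$, with the induced metric, leaves the defects unchanged and gives
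\begin{equation}\label{heights}
1-\eps\le\lim_\nu\frac{{\rm h}_{D_i}(P_\nu)}{H_\nu}\le1\qquad\text{for all }i.
\end{equation}
Next replace $X$ by a normal birational model on which the family is principal. All but finitely many $P_\nu$ lift to it.

\medskip
{\it Step 2: we construct admissible families.} For each $\nu$ and each $v\in S$, arrange the numbers $\lambda_{D_i,v}(P_\nu)$ in decreasing order, breaking ties by index. Let $I_s(\nu,v)$ be the set of the first $s$ indices. For a set $I$ with $s$ elements, put
$$\tau_{I,\nu}=\frac1{H_\nu}\sum_{v\in S,\ I_s(\nu,v)=I}\ \min_{i\in I}\lambda_{D_i,v}(P_\nu).$$
Each minimum here is the $s$-th largest of the $r$ numbers. Hence
\begin{equation}\label{sums}
\sum_{I\ne\emptyset}\tau_{I,\nu}=\sum_{i=1}^r\frac{{\rm m}_S(D_i;P_\nu)}{H_\nu},
\qquad
\sum_{\#I=s,\ I\ni i}\tau_{I,\nu}\le\frac{{\rm m}_S(D_i;P_\nu)}{H_\nu}\le1+o(1).
\end{equation}
After extraction, each $\tau_{I,\nu}$ has a limit $\tau_I$, and \eqref{a} holds for every $s$.

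The effective divisors $D_i-F_I$, for $i\in I$, have no common point. Therefore
$$\min_{i\in I}\lambda_{D_i,v}=\lambda_{F_I,v}+O(1).$$
In particular $\tau_I=0$ when $F_I=0$.

Fix $s$ with $\mathcal P_s\neq\emptyset$. Let $a\in\NN^r-\{0\}$ and $L=\sum_ia_iD_i$. Lemma \ref{bases} and Proposition \ref{sub}(a), applied with arbitrarily small errors, give
$$\sum_{v\in S}\max_{I\in\mathcal P_s}\beta(L;F_I)\,\lambda_{F_I,v}(P_\nu)\le(1+o(1))\,{\rm h}_L(P_\nu).$$
Divide by $H_\nu$ and use \eqref{heights}. In the limit we obtain \eqref{b} for this $a$. By homogeneity and continuity, \eqref{b} holds for all $a\in\RR_+^r-\{0\}$.

So $(\tau_I)_{I\in\mathcal P_s}$ is admissible for each $s$, and $\sum_{I\neq\emptyset}\tau_I\le\mu^*$. By \eqref{heights} and \eqref{sums},
$$c\le\limsup_\nu\sum_i\df_S(D_i;P_\nu)\le\frac{\mu^*}{1-\eps},$$
which contradicts the choice of $\eps$.
\end{proof}

\subsection{Analytic case}

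\begin{theorem}\label{critB}
Let $D_1,\dots,D_r$ be nef and big effective divisors on a complex projective variety $X$, and let $f$ be a Zariski dense entire curve on $X$. As $t\to\infty$ outside a set of finite Lebesgue measure,
$$\sum_{i=1}^r\frac{{\rm m}_{D_i;f}(t)}{{\rm T}_{D_i;f}(t)}\le\mu^*(D_1,\dots,D_r)+o(1).$$
In particular $\sum_i\df(D_i;f)\le\mu^*(D_1,\dots,D_r)$.
\end{theorem}

\begin{proof}
{\it Step 1: the exceptional set.} For each tuple $(n_1,\dots,n_r)$ of positive integers, fix a normal model on which the family $(n_iD_i)$ is principal. The curve $f$ lifts to it. For each $s$, each $a\in\NN^r-\{0\}$ and each rational error in $(0,1)$, fix bases given by Lemma \ref{bases} for $L=\sum_ia_in_iD_i$ and the divisors $F_I$, $I\in\mathcal P_s$. Apply Proposition \ref{sub}(b) to them.

We get countably many sets $\Sigma_1,\Sigma_2,\dots$ of finite measure. Removing a bounded part from $\Sigma_j$ makes its measure at most $2^{-j}$. Let $\Sigma$ be the union of the remaining parts. Along any sequence $t_\nu\to\infty$ outside $\Sigma$, each of our inequalities holds for large $\nu$.

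\medskip
{\it Step 2: admissible families.} Suppose that the sum in the statement is at least $c>\mu^*$ along such a sequence. Fix $0<\eps<1$ with $\mu^*<(1-\eps)c$. Since $f$ is dense and $D_i$ is big, ${\rm T}_{D_i;f}$ is comparable to ${\rm T}_{A;f}$ for $A$ ample, and it tends to infinity. As in the arithmetic case, we pass to a subsequence, to multiples of the $D_i$, and to the chosen model. We then have $H_\nu\to\infty$ with $\lim_\nu{\rm T}_{D_i;f}(t_\nu)/H_\nu\in[1-\eps,1]$ for all $i$.

Define $I_s(\nu,\varphi)$ by ordering the numbers $\lambda_{D_i}(f(t_\nu e^{i\varphi}))$. For $\#I=s$, put
$$\tau_{I,\nu}=\frac1{H_\nu}\int_{\{\varphi\,:\,I_s(\nu,\varphi)=I\}}\min_{i\in I}\lambda_{D_i}(f(t_\nu e^{i\varphi}))\,\frac{{\rm d}\varphi}{2\pi}.$$
By the first main theorem, \eqref{sums} holds with ${\rm m}_{D_i;f}(t_\nu)$ in place of ${\rm m}_S(D_i;P_\nu)$. After extraction we obtain limits $\tau_I$. They vanish when $F_I=0$, and they satisfy \eqref{a}. They satisfy \eqref{b} by Step 1, since $\min_{i\in I}\lambda_{D_i}=\lambda_{F_I}+O(1)$. Hence $c\le\mu^*/(1-\eps)$, a contradiction.
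\end{proof}

\section{Proof of Theorem \ref{geo}}

We may assume that the base field is algebraically closed. Let $X$ be a normal projective variety of dimension $n$, with $1\le n\le d$. For a nef and big $\RR$-divisor $L$, a nef $\RR$-divisor $M$, and a positive real multiple $F$ of an effective divisor, we put
$$u(L;M)=\frac{n\langle L^{n-1}M\rangle}{\langle L^n\rangle},\qquad p(L;F)=1-\frac{\vol(L-F)}{\vol(L)}.$$
Thus $p(L;F)$ is the proportion of sections lost by vanishing along $F$. It increases with $F$. We begin by comparing its values for two polarizations.

\begin{lemma}\label{transfer}
We have $p(L;F)\le e^{u(L;M)}\,p(L+M;F)$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{mono}
\vol(L)-\vol(L-F)\le\vol(L+M)-\vol(L+M-F).
\end{equation}
By continuity and homogeneity, we may assume that $L$, $F$ and $M$ are divisors and that $M$ is very ample. Choose a non-zero $\sigma\in\Gamma(X,M)$ whose divisor has no component in common with $F$. As $X$ is normal, multiplication by $\sigma^k$ induces an injection
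$$\Gamma(X,kL)/\Gamma(X,kL-kF)\longrightarrow\Gamma(X,kL+kM)/\Gamma(X,kL+kM-kF).$$
Letting $k\to\infty$ gives \eqref{mono}.

Put $u=u(L;M)$. The Khovanskii--Teissier inequalities \cite[\S1.6]{Laz} give $\langle L^{n-j}M^j\rangle\le(u/n)^j\langle L^n\rangle$ for $0\le j\le n$. So $\vol(L+M)\le(1+u/n)^n\vol(L)\le e^u\vol(L)$. The lemma follows on dividing \eqref{mono} by $\vol(L)$.
\end{proof}

The next lemma says that divisors with little overlap cannot all be costly. Its proof borrows the symmetrization argument that Nisan and Szegedy \cite{NS} used for Boolean functions.

\begin{lemma}\label{overlap}
Let $L$ be nef and big. Let $E_1,\dots,E_m$ be positive real multiples of effective divisors, at most $k$ of which pass through any point. Suppose that $L-\sum_{j\in G}E_j$ is nef for every $G\subset\{1,\dots,m\}$. Then
$$\sum_{j=1}^mp(L;E_j)\le k^2.$$
\end{lemma}

\begin{proof}
For $t\in[0,1]$, let $\xi_1,\dots,\xi_m$ be independent random variables, equal to $1$ with probability $t$ and to $0$ otherwise. Put
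$$\Phi(t)=\frac1{\langle L^n\rangle}\,\EE\Bigl\langle\Bigl(L-\sum_j\xi_jE_j\Bigr)^n\Bigr\rangle.$$
By nefness these self-intersections are volumes, so $0\le\Phi\le1$ on $[0,1]$. Expand the $n$-th power. A term that involves more than $k$ distinct $E_j$ vanishes, because their supports have no common point. So $\Phi$ is a polynomial of degree at most $k$. Moreover $\Phi'(0)=-\sum_jp(L;E_j)$.

A.~A.~Markov's inequality states that a real polynomial of degree at most $k$, bounded in absolute value by $1$ on $[-1,1]$, has derivative bounded by $k^2$ there. Applied to $y\mapsto2\Phi(\frac{y+1}2)-1$, it gives $|\Phi'(0)|\le k^2$.
\end{proof}

From now on, $D_1,\dots,D_r$ and $\delta$ are as in Theorem \ref{geo}.

\begin{lemma}\label{EJb}
Let $J\subset I\subset\{1,\dots,r\}$ and $1\le b\le\#J$.
\begin{itemize}
\item[(a)] The divisor $\sum_{i\in I}D_i-E_{J,b}$ is nef.
\item[(b)] We have $E_{J,b}\ge bF_I$.
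\item[(c)] Each point of $E_{J,b}$ lies on $D_i$ for at least $\#J-b+1$ indices $i\in J$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ run over the subsets of $J$ with $b$ elements. The line bundle attached to the divisor in (a) is a quotient of $\bigoplus_B\mathcal O_X(\sum_{i\in I-B}D_i)$. On any integral curve, one of these nef summands maps to it non-trivially, so its degree is non-negative. Part (b) holds because $\sum_{i\in B}D_i\ge bF_I$ for every $B$. Finally, a point that avoids $D_i$ for $b$ indices $i\in J$ avoids $E_{J,b}$, which gives (c).
\end{proof}

Fix $s$ and an admissible family $(\tau_I)_{I\in\mathcal P_s}$ with sum $Q>0$. A {\it random set} will mean an element of $\mathcal P_s$ that equals $I$ with probability $\tau_I/Q$. By \eqref{a}, a random set contains a given index with probability at most $1/Q$. Put
$$M_I=\frac1s\sum_{i\in I}D_i,\qquad\overline M=\frac1Q\sum_I\tau_IM_I.$$
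In each of these combinations of the $D_i$, the coefficients add up to $1$.

\begin{proposition}\label{sample}
Let $L_0$ be a nef and big $\RR$-divisor. Let $0<\eta<1/2$, $x>0$, $p_0>0$ and $m\ge1$. Let $I_1,\dots,I_m$ be independent random sets, and put $L=L_0+x\sum_{j=1}^mM_{I_j}$. Then
$$\Prob\Bigl(p\bigl(L;(1-2\eta)xF_{I_m}\bigr)>p_0\Bigr)\le\frac{m-1}{\eta Q}+\frac1{mp_0}\Bigl(\frac\delta{\eta s}\Bigr)^2.$$
\end{proposition}

\begin{proof}
Put $J_j=I_j-\bigcup_{j'\ne j}I_{j'}$. These sets are pairwise disjoint. Call $j$ {\it good} if $\#J_j\ge(1-\eta)s$. The expected size of $I_m-J_m$ is at most $s(m-1)/Q$. So $m$ fails to be good with probability at most $(m-1)/(\eta Q)$.

Let $b=\lceil(1-2\eta)s\rceil$. For good $j$ we have $1\le b\le\#J_j$, and we put $E_j=\frac xsE_{J_j,b}$. By Lemma \ref{EJb}(c), a point of $E_j$ lies on $D_i$ for more than $\eta s$ indices $i\in J_j$. As the $J_j$ are disjoint, at most $\delta/(\eta s)$ of the $E_j$ pass through any point. By Lemma \ref{EJb}(a), each $xM_{I_j}-E_j$ is nef, so $L-\sum_{j\in G}E_j$ is nef for every set $G$ of good indices.

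We can therefore apply Lemma \ref{overlap}. Since $E_j\ge(1-2\eta)xF_{I_j}$ by Lemma \ref{EJb}(b), we get
$$\sum_{j\text{ good}}p\bigl(L;(1-2\eta)xF_{I_j}\bigr)\le\Bigl(\frac\delta{\eta s}\Bigr)^2$$
for every outcome. The construction is symmetric in $I_1,\dots,I_m$, hence
$$\EE\Bigl[\mathbf 1_{\{m\text{ good}\}}\;p\bigl(L;(1-2\eta)xF_{I_m}\bigr)\Bigr]\le\frac1m\Bigl(\frac\delta{\eta s}\Bigr)^2.$$
Dividing by $p_0$ bounds the probability that $m$ is good and that the event in the statement occurs.
\end{proof}

We now bound $Q$. Part (a) below is in essence the estimate behind the bounds of \cite{Lev,Aut1}.

\begin{theorem}\label{Qs}
\begin{itemize}
\item[(a)] We have $Q_s\le2d$ for every $s$.
\item[(b)] Put $\ell=\ln d$. There is an absolute constant $d_0$ such that, if $d\ge d_0$ and $s\ge\delta/\ell^2$, then
$$Q_s\le\frac d{\ell-21\ln\ell-7}.$$
\end{itemize}
\end{theorem}

\begin{proof}
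We keep the admissible family $(\tau_I)$, and we let $I$ be a random set.

(a) Put $u_I=u(\overline M;M_I)>0$, so that $\EE\,u_I=n$. Since $F_I\le M_I$, Siu's inequality \cite[Theorem 2.2.15 and Example 2.2.33]{Laz} gives
$$\vol(\overline M-xF_I)\ge\vol(\overline M-xM_I)\ge(1-xu_I)\vol(\overline M)\qquad(x\ge0).$$
So $\beta(\overline M;F_I)\ge1/(2u_I)$. By \eqref{b} and Jensen's inequality, $1\ge Q\,\EE\,\beta(\overline M;F_I)\ge Q/(2n)$.

\medskip
(b) We take $d$ large, and we may assume $Q\ge d/\ell$. Put
$$\eta=\frac1\ell,\qquad R=\lceil\ell^2\rceil,\qquad m=\Bigl\lceil\frac d{\ell^8}\Bigr\rceil,\qquad p_0=\frac{\ell^{20}}d,\qquad\Lambda=\ell-21\ln\ell.$$
Note that $e^\Lambda p_0=\eta$. Take random sets $I_{x,j}$, for integers $1\le x\le R$ and $1\le j\le m-1$, such that these sets and $I$ are all independent. Our polarization is
$$L=d\,\overline M+\sum_{x=1}^Rx\sum_{j=1}^{m-1}M_{I_{x,j}}.$$
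Its coefficients add up to at most $d+(m-1)R^2\le(1+\eta)d$. As $L$ is independent of $I$, averaging \eqref{b} gives
\begin{equation}\label{upper}
Q\;\EE\,\beta(L;F_I)\le(1+\eta)\,d.
\end{equation}

For $1\le x\le R$, let $\mathcal A_x$ be the event
$$p\bigl(L+xM_I;(1-2\eta)xF_I\bigr)>p_0.$$
Condition on the sets $I_{x',j}$ with $x'\ne x$, and apply Proposition \ref{sample} to $I_{x,1},\dots,I_{x,m-1},I$. Since $\delta/(\eta s)\le\ell^3$, both terms of the bound are at most $\ell^{-6}$. So the union $\mathcal A$ of the events $\mathcal A_x$ has probability at most $2R\ell^{-6}$.

Put $u=u(L;M_I)>0$. Since $L-d\,\overline M$ is nef,
$$\EE\,u=\EE\,u(L;\overline M)\le\frac nd\le1.$$
Let $y=\min(R,\lfloor\Lambda/u\rfloor)$. Suppose that $y\ge1$ and that $\mathcal A$ does not occur. Lemma \ref{transfer}, with $M=yM_I$, gives
$$p\bigl(L;(1-2\eta)yF_I\bigr)\le e^{yu}p_0\le e^\Lambda p_0=\eta.$$
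Thus $\vol(L-xF_I)\ge(1-\eta)\vol(L)$ for all real $x\in[0,(1-2\eta)y]$, and therefore
$$\beta(L;F_I)\ge(1-3\eta)\,y.$$
This last inequality is trivial when $y=0$, so it holds everywhere outside $\mathcal A$.

The number $\Lambda/(u+\eta)$ is at most $\Lambda/u$ and at most $R$. Hence $y\ge\Lambda/(u+\eta)-1$. Jensen's inequality and the bound $\eta\Lambda\le1$ give
$$\EE\,y\ge\frac\Lambda{1+\eta}-1\ge\Lambda-2.$$
The event $\mathcal A$ contributes at most $2R^2\ell^{-6}\le1$ to this expectation. We obtain
$$\EE\,\beta(L;F_I)\ge(1-3\eta)(\Lambda-3)\ge\Lambda-6.$$
With \eqref{upper}, this gives $Q\le(1+\eta)d/(\Lambda-6)\le d/(\Lambda-7)$.
\end{proof}

We have $Q_s=0$ for $s>\delta$, so part (a) gives $\mu(D_1,\dots,D_r)\le2d\delta$. For $d\ge d_0$, we use (a) when $s<\delta/\ell^2$ and (b) otherwise. This gives
$$\mu(D_1,\dots,D_r)\le\Bigl(\frac{2d}{\ell^2}+\frac d{\ell-21\ln\ell-7}\Bigr)\delta.$$
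Let $\kappa_d$ be the smaller of the two coefficients of $\delta$ when $d\ge d_0$, and let $\kappa_d=2d$ otherwise. Theorem \ref{geo} is proved.

\section{Geometry again: proof of Theorem \ref{ex}}

\subsection{The divisors}

We use homogeneous coordinates $(z_0:z_1)$ on $\PP^1$, $(x_{j,0}:\dots:x_{j,k})$ on the $j$-th copy of $\PP^k$, $(y_0:y_1:\dots)$ on the last factor of $Z$, and $(u_0:\dots:u_M)$ on $\PP^M$. Let $H_0,H_1,\dots,H_{N+1}$ be the hyperplane classes of the successive factors of $Z$, and let $A$ be their sum.

Define $\alpha_0=0$ and $\alpha_{l+1}=1+g\alpha_l$, so that $\alpha_{k+1}=\gamma$. With the convention $x_{j,k+1}=0$, put
$$\sigma_{j,l}=z_0\,x_{j,l+1}\,x_{j,0}^{g-1}-(z_1-jz_0)\,x_{j,l}^g\ \in\ \Gamma(Z,H_0+gH_j)\qquad(1\le j\le N,\ 0\le l\le k).$$
Let $W_j\subset Z$ be the common zero set of $\sigma_{j,0},\dots,\sigma_{j,k}$.

\begin{lemma}\label{W}
The sets $W_j$ are pairwise disjoint and have dimension at most $n-2$.
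\end{lemma}

\begin{proof}
At a point of $W_j$ with $z_1\ne jz_0$, the equations for $l=k,k-1,\dots,0$ give in turn $x_{j,k}=\dots=x_{j,0}=0$, which is impossible. So $W_j$ lies in the fibre $z_1=jz_0$. This fibre is irreducible, and $\sigma_{j,0}$ does not vanish identically on it.
\end{proof}

Choose an integer $a\ge1$ so large that
\begin{equation}\label{choice}
\frac{a\gamma}C>\theta,\qquad\text{where }C=a(N+g\gamma)+N+N\gamma.
\end{equation}
The class $L_j=a(H_0+gH_j)+A$ is very ample on $Z$. Let $V_j\subset\Gamma(Z,L_j)$ be spanned by the products $\sigma_{j,l}^a\,\sigma$, with $0\le l\le k$ and $\sigma\in\Gamma(Z,A)$. On $X$, consider the linear system
$$V_j'=u_0V_j+\sum_{i=1}^Mu_i\,\Gamma(Z,L_j).$$
Its members are very ample divisors, and its base locus is $W_j\subset Z\subset X$.

We choose $M$ members of each $V_j'$, one after another. When choosing a member of $V_j'$, we consider all intersections of $X$, of $Z$, or of one of the $W_{j'}$ with any collection of the divisors already chosen. We require that the new divisor contain no irreducible component of these intersections, except those that lie in $W_j$. This excludes finitely many proper subspaces of $V_j'$, so it can be done over $\QQ$. Call the resulting divisors $D_1,\dots,D_r$.

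Let $\Gamma$ be an irreducible component of an intersection of $q$ of them. If $\Gamma$ lies in no $W_j$, it has codimension $q$, by induction on $q$. Suppose that $\Gamma\subset W_j$. At least $q-M$ of the $q$ divisors come from systems whose base locus is disjoint from $W_j$, and they cut $W_j$ properly. So
$$\dim\Gamma\le n-2-(q-M)<\dim X-q.$$
Thus the $D_i$ meet properly. No $W_j$ contains $Z$ or a divisor of $Z$, so our requirement also gives the other assertions of (i).

We shall use two properties of a divisor $D_i$ chosen in $V_j'$. Its restriction to $Z$ has class $L_j$, and at each fixed place,
\begin{equation}\label{norm}
\|1_{D_i}\|=O\Bigl(\max_l\|\sigma_{j,l}\|^a\Bigr)\qquad\text{on }Z.
\end{equation}

\subsection{The rational points}

Let $p_1,\dots,p_N$ be distinct primes and let $S=\{\infty,p_1,\dots,p_N\}$. For an integer $T\ge2$, let $q_j$ be the least power of $p_j$ with $q_j\ge e^T$. Let $\mathcal E_T\subset Z(\QQ)$ be the set of points with $z_0=x_{j,0}=y_0=1$ whose other coordinates are integers satisfying
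$$\begin{array}{lll}
0\le z_1<Tq_1\cdots q_N,&\quad z_1\equiv j\pmod{q_j}&\quad(1\le j\le N),\\[3pt]
0\le x_{j,l}<Tq_j^\gamma,&\quad x_{j,l}\equiv(z_1-j)^{\alpha_l}\pmod{q_j^\gamma}&\quad(1\le j\le N,\ 1\le l\le k),\\[3pt]
0\le y_i<T&&\quad(i\ge1).
\end{array}$$
There are $T$ choices for $z_1$ and then, independently, $T$ choices for each other coordinate. So no non-zero polynomial of degree less than $T$ vanishes on $\mathcal E_T$. Hence $\bigcup_{T\ge T_0}\mathcal E_T$ is Zariski dense in $Z$ for every $T_0$.

Let $P\in\mathcal E_T$ lie outside $\bigcup_iD_i$. Up to errors $O(\ln T)$, its heights with respect to $H_0$, to $H_j$ ($1\le j\le N$) and to $H_{N+1}$ are at most $NT$, $\gamma T$ and $0$. So for every $i$,
$${\rm h}_{D_i}(P)\le CT+O(\ln T).$$

The congruence for $x_{j,l}$ also holds for $l=0$. It holds for $l=k+1$ as well, because $q_j^\gamma$ divides $(z_1-j)^\gamma$. Since $\alpha_{l+1}=1+g\alpha_l$, every integer $\sigma_{j,l}(P)$ is divisible by $q_j^\gamma$. If $D_i$ comes from $V_j'$, then \eqref{norm} at the place $p_j$ gives
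$${\rm m}_S(D_i;P)\ge\lambda_{D_i,p_j}(P)\ge a\gamma T-O(1).$$
By \eqref{choice}, we have $\df_S(D_i;P)\ge\theta$ for all $i$ once $T$ is large. This proves (ii).

\subsection{The entire curve}

Let $\zeta$ be the coordinate on $\CC$, and put $w=\operatorname{Re}(\zeta^N)$. The set $\{w>0\}$ is a union of $N$ open sectors $U_1,\dots,U_N$, which play the role of the primes $p_j$. Reduction modulo $q_j^\gamma$ is replaced by the following splitting. It is a form of the classical construction of entire functions by Cauchy integrals.

\begin{lemma}\label{split}
Let $\phi$ be an entire function of polynomial growth on $\{0\le w\le1\}$. For each $j$, there is an entire function $[\phi]_j$ such that $[\phi]_j-\mathbf 1_{U_j}\phi$ has polynomial growth on $\CC$.
\end{lemma}

\begin{proof}
Let $\chi:\RR\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Then $\chi_j=\mathbf 1_{U_j}\,\chi(w)$ is smooth. The function $\psi=\phi\,\partial\chi_j/\partial\bar\zeta$ is supported in $\{1/2\le w\le1\}$ and has polynomial growth. For a large integer $m$, the function $\zeta^{-m}\psi$ is therefore bounded and integrable. Its convolution $h$ with $1/(\pi\zeta)$ is bounded and satisfies $\partial h/\partial\bar\zeta=\zeta^{-m}\psi$. We take $[\phi]_j=\chi_j\phi-\zeta^mh$.
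\end{proof}

Define the entire function
$$z=e^{-\zeta^N}\sum_{j=1}^Nj\,\bigl[e^{\zeta^N}\bigr]_j.$$
Then $e^w\bigl(z-\sum_jj\mathbf 1_{U_j}\bigr)$ has polynomial growth on $\CC$. In particular $z$ has polynomial growth on $\{w\ge0\}$. It tends to $j$ along the bisector of $U_j$, so it is not constant.

Put $z_0=y_0=1$, $z_1=z$, and
$$x_{j,l}=\bigl[e^{\gamma\zeta^N}(z-j)^{\alpha_l}\bigr]_j+\xi_{j,l}\qquad(1\le j\le N,\ 0\le l\le k),$$
where $\xi_{j,0}=0$. For the $\xi_{j,l}$ with $l\ge1$ and the $y_i$ with $i\ge1$, we take exponentials $e^{\omega\zeta}$ that are algebraically independent over the field generated over $\CC$ by $z$ and the brackets above. This is possible because that field has finite transcendence degree, while exponentials with $\QQ$-linearly independent frequencies are algebraically independent.

No $x_{j,0}$ vanishes identically, since it grows faster than any polynomial along the bisector of $U_j$. After removing common zeros in each factor, these functions define an entire curve $f$ on $Z$. Its affine coordinates are algebraically independent, so $f$ is Zariski dense in $Z$.

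Write $O^*(\psi)$ for a function bounded in absolute value by $c\,e^{c|\zeta|}\psi$ for some constant $c$. For a radius $t\ge1$, put $T=t^N/(\pi N)$. On the circle $|\zeta|=t$, the mean of $w\mathbf 1_{U_j}$ is $T$ and the mean of $\max(-w,0)$ is $NT$. We have
$$z=O^*\bigl(e^{\max(-w,0)}\bigr),\qquad x_{j,l}=O^*\bigl(e^{\gamma w\mathbf 1_{U_j}}\bigr),\qquad y_i=O^*(1).$$
Up to errors $O(t)$, the characteristic functions of $f$ with respect to $H_0$, to $H_j$ ($1\le j\le N$) and to $H_{N+1}$ are thus at most $NT$, $\gamma T$ and $0$. So $f$ has finite order, and for every $i$,
\begin{equation}\label{T}
{\rm T}_{D_i;f}(t)\le CT+O(t).
\end{equation}

Now work on $U_j$, where $z-j=O^*(e^{-w})$. Use the rescaled coordinates $\tilde x_l=e^{-\gamma\zeta^N}x_{j,l}$. They satisfy
$$\tilde x_l=(z-j)^{\alpha_l}+O^*(e^{-\gamma w})\qquad(0\le l\le k+1);$$
for $l=k+1$, this is because $\tilde x_{k+1}=0$ and $\alpha_{k+1}=\gamma$. Since $\alpha_{l+1}=1+g\alpha_l$, we get
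$$\tilde x_{l+1}\tilde x_0^{\,g-1}-(z-j)\,\tilde x_l^{\,g}=O^*(e^{-\gamma w})\qquad(0\le l\le k).$$
So $\|\sigma_{j,l}\circ f\|=O^*(e^{-\gamma w})$ at the points of $U_j$ where $|\tilde x_0|\ge1/2$. At the other points of $U_j$ we have $1/2\le|\tilde x_0-1|=O^*(e^{-\gamma w})$, and the same estimate holds because $\|\sigma_{j,l}\|$ is bounded on $Z$.

If $D_i$ comes from $V_j'$, we conclude from \eqref{norm} that
\begin{equation}\label{m}
{\rm m}_{D_i;f}(t)\ge a\gamma T-O(t).
\end{equation}
As $N\ge2$, we have $t=o(T)$. By \eqref{choice}, \eqref{T} and \eqref{m}, we obtain $\df(D_i;f)\ge a\gamma/C>\theta$ for all $i$. This proves (iii), and with it Theorem \ref{ex}. \qed

\end{document}
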